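\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{fact}[thm]{Fact}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\one}{\mathbf 1}
\newcommand{\Hess}{D^2_{\C}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}
\title{The Gaussian correlation inequality\\ for balanced pseudoconvex sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that balanced pseudoconvex sets are positively correlated under the complex Gaussian measure, and we determine the equality cases. This is the complex counterpart of Royen's theorem, and it contains the inequality of Barthe and Cordero-Erausquin for plurisubharmonic functions. The circle may act with arbitrary positive weights, but the symmetry cannot be replaced by a centering condition. The proof rests on a formula for second moments, obtained by localization on a space of polynomial maps.
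\end{abstract}

\section{Introduction}

The starting point of this paper is a theorem of Barthe and Cordero-Erausquin \cite{BC} on the standard complex Gaussian measure $d\gamma(z)=\pi^{-n}e^{-|z|^2}d\ell(z)$, where $\ell$ is Lebesgue measure on $\C^n$. They proved that
\begin{equation}\label{eq:cor}
\int fg\,d\gamma\ \ge\ \int f\,d\gamma\int g\,d\gamma
\end{equation}
when $f$ and $g$ are plurisubharmonic (psh) functions of moderate growth and $f(e^{i\theta}z)=f(z)$ for all real $\theta$. Their proof was later shortened by Huang \cite{Huang}.

The real model for \eqref{eq:cor} is Hu's inequality for two convex functions \cite{Hu}. In $\R^n$ much more is known. Harg\'e \cite{Harge} treated a convex function against a log-concave one, and Royen \cite{Royen} proved the Gaussian correlation conjecture for symmetric convex \emph{sets} (see also \cite{LM,Milman}). Nakamura and Tsuji \cite{NT} then relaxed symmetry to the vanishing of the Gaussian barycenters, and found the equality cases. We ask which of these results survive when convexity is weakened to pseudoconvexity. The known proofs for sets do not apply: they either write a convex set as an intersection of slabs, or use the stability of log-concavity under convolution.

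Fix positive integers $m_1,\dots,m_n$, called the \emph{weights}, and put
\[
\delta_\lambda z=(\lambda^{m_1}z_1,\dots,\lambda^{m_n}z_n),\qquad \lambda\in\C,\ z\in\C^n .
\]
The main case is $m_1=\dots=m_n=1$, where $\delta_\lambda z=\lambda z$. A function $f$ is \emph{invariant} if $f\circ\delta_\lambda=f$ whenever $|\lambda|=1$. A set $A$ is \emph{balanced} if $\delta_\lambda A\subset A$ whenever $|\lambda|\le1$. We write $\cB$ for the class of balanced pseudoconvex open subsets of $\C^n$, the empty set included; see \cite{HorBook} for the standard facts on pseudoconvexity.

The class $\cB$ is stable under finite intersections. It contains the sublevel sets $\{f<t\}$ of every invariant psh function $f$, because $\lambda\mapsto f(\delta_\lambda z)$ is radial and subharmonic, hence nondecreasing in $|\lambda|$. Typical non-convex members, for unit weights, are the sets $\{|P|<t\}$ with $P$ a homogeneous polynomial, and the set of square matrices of spectral radius less than $t$.

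Finally, let $X,X'$ be independent vectors with law $\gamma$. For $\rho\in[0,1]$ let $Y_\rho$ be the vector with coordinates $\rho^{m_j}X_j+\sqrt{1-\rho^{2m_j}}\,X'_j$. It has law $\gamma$ too. Here is the main theorem.

\begin{thm}[Correlation for pseudoconvex sets]\label{thm:main}
Let $A,B\in\cB$. The function $\rho\mapsto\mathbb P(X\in A,\,Y_\rho\in B)$ is nondecreasing on $[0,1]$. In particular
\begin{equation}\label{eq:gci}
\gamma(A\cap B)\ \ge\ \gamma(A)\,\gamma(B).
\end{equation}
If $A$ and $B$ are nonempty, equality holds in \eqref{eq:gci} if and only if there is a complex subspace $E\subset\C^n$ such that $A+E^\perp=A$ and $B+E=B$.
\end{thm}

For unit weights the class $\cB$ is stable under linear preimages, so \eqref{eq:gci} holds for every centered complex Gaussian measure, that is, every $\C$-linear image of $\gamma$.

We turn to consequences. The first is that \eqref{eq:cor} holds under an assumption on the sublevel sets of $f$ alone. We write $g^\circ(z)=\frac1{2\pi}\int_0^{2\pi}g(\delta_{e^{i\theta}}z)\,d\theta$.

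\begin{thm}[Correlation for functions]\label{thm:fun}
Let $f,g:\C^n\to[-\infty,\infty]$ with $f,g,fg\in L^1(\gamma)$. Assume that $\{f<t\}\in\cB$ for all real $t$, and that $g$ either has the same property or is an arbitrary psh function. Then \eqref{eq:cor} holds. There is equality if and only if, for some complex subspace $E$, the functions $f$ and $g^\circ$ factor through the orthogonal projections onto $E$ and $E^\perp$ respectively.
\end{thm}

The theorem of \cite{BC} is the case of unit weights and psh functions $f,g$. But one may now compose an invariant psh function with any continuous nondecreasing function, convex or not. For instance, if $\varphi,\psi$ are invariant psh functions and $g$ is psh, then, when the integrals converge absolutely,
\[
\int e^{-\varphi-\psi}\,d\gamma\ge\int e^{-\varphi}d\gamma\int e^{-\psi}d\gamma
\qquad\text{and}\qquad
\int g\,e^{-\varphi}\,d\gamma\le\int g\,d\gamma\int e^{-\varphi}d\gamma .
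\]
The second inequality is a complex version of Harg\'e's theorem.

The result of \cite{BC} was motivated by a moment inequality of Arias de Reyna \cite{Arias}, which it extends to positive moments of homogeneous polynomials. Positive moments of real Gaussian variables and of Wishart minors have since been treated in \cite{OG} and \cite{Wang}. For complex polynomials we now obtain an inequality between distribution functions, and with it the moments of either sign.

\begin{thm}\label{thm:poly}
Let $P_1,\dots,P_N$ be nonzero homogeneous polynomials on $\C^n$, of any degrees, and let $1\le k<N$. For all $t_1,\dots,t_N>0$,
\[
\gamma\big(|P_j|<t_j,\ j\le N\big)\ \ge\ \gamma\big(|P_j|<t_j,\ j\le k\big)\;\gamma\big(|P_j|<t_j,\ j>k\big).
\]
Moreover, let $u=\prod_{j\le k}|P_j|^{\alpha_j}$ and $v=\prod_{j>k}|P_j|^{\alpha_j}$ with $\alpha_j\ge0$, and let $s,t\in\R$. Then, in $(0,\infty]$,
\[
\int u^sv^t\,d\gamma\ \ge\ \int u^s\,d\gamma\int v^t\,d\gamma\qquad\text{if } st\ge0,
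\]
and the reverse inequality holds if $st\le0$.
\end{thm}

It remains to see whether the symmetry can be weakened. Call a set $A$ \emph{holomorphically centered} if $\int_AP\,d\gamma=P(0)\gamma(A)$ for every holomorphic polynomial $P$. Balanced sets have this property, and in view of \cite{NT} one could hope that it is enough. It is not.

\begin{thm}[The symmetry assumption]\label{thm:sym}
\begin{enumerate}
\item[(a)] Let $\Gamma$ be a compact abelian subgroup of $U(n)$. Inequality \eqref{eq:gci} holds for all sublevel sets $A,B$ of $\Gamma$-invariant psh functions if and only if every $\Gamma$-invariant holomorphic polynomial is constant.
\item[(b)] There are holomorphically centered pseudoconvex domains $A=-A$ and $B=-B$ in $\C^3$, containing the origin, such that $\gamma(A\cap B)<\gamma(A)\gamma(B)$.
\end{enumerate}
\end{thm}

We follow Royen in differentiating with respect to the correlation and reducing the sign of the derivative to the monotonicity of a determinant. The new ingredient is a formula which makes this reduction possible for general psh weights. It is proved in Section~\ref{sec:loc}. Section~\ref{sec:proof} contains the proof of Theorem~\ref{thm:main} and of its two consequences, and Section~\ref{sec:sym} that of Theorem~\ref{thm:sym}.

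\section{Localization}\label{sec:loc}

Our aim is to write the second moments of a measure $e^{-V}d\ell$ as averages of inverses of positive matrices that depend \emph{linearly} on $V$. We work on $\C^N$ with weights $m_1,\dots,m_N$, and put $\Lambda=\mathrm{diag}(m_1,\dots,m_N)$ and $\langle z,w\rangle=\sum z_j\overline{w_j}$. For a smooth real function $V$, define the Hermitian operator $\Hess V$ and the function $\cE V$ by
\[
\langle \Hess V(z)\,w,w\rangle=\sum_{j,k}\partial^2_{z_j\overline{z_k}}V(z)\,w_j\overline{w_k},
\qquad
\cE V(z)=\sum_j m_jz_j\,\partial_{z_j}V(z).
\]
If $V$ is invariant, then $\cE V$ is real and $\cE V(z)=\frac12\frac{d}{dr}\big|_{r=1}V(\delta_rz)$.

Let $\cS$ be the space of smooth real invariant functions whose derivatives of all orders have at most polynomial growth. Let $\cS_+$ be the set of $V\in\cS$ such that $\Hess V\ge\epsilon I$ everywhere, for some $\epsilon>0$. For such a $V$ the function $V-\epsilon|z|^2$ is invariant and psh, so it is nondecreasing along $r\mapsto\delta_rz$. Hence
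\begin{equation}\label{eq:coercive}
V(z)\ge V(0)+\epsilon|z|^2,\qquad \cE V(z)\ge\epsilon|z|^2 .
\end{equation}
These bounds justify the integrations by parts and the differentiations of integrals over $\C^N$ below.

We need a special case of the formula of Duistermaat and Heckman \cite{DH}. It has a short direct proof.

\begin{fact}[Duistermaat--Heckman formula]\label{fact:DH}
For every $u\in\cS_+$,
\[
\int_{\C^N}e^{-\cE u}\det\Hess u\;d\ell=\frac{\pi^N}{m_1\cdots m_N}.
\]
\end{fact}

\begin{proof}
This is clear for $u=|z|^2$. In general put $v=u-|z|^2$ and $u_t=|z|^2+tv$, which belongs to $\cS_+$ for $t\in[0,1]$. Let $U_{jk}=\partial_{\overline{z_k}}\partial_{z_j}u_t$ and let $c_{jk}$ be the cofactors of the matrix $U$. As for any Jacobian matrix, $\sum_k\partial_{\overline{z_k}}c_{jk}=0$. Also $\partial_{\overline{z_k}}\cE u_t=\sum_lm_lz_lU_{lk}$, so that $\sum_kc_{jk}\,\partial_{\overline{z_k}}\cE u_t=m_jz_j\det U$. Therefore
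\[
\partial_t\big(e^{-\cE u_t}\det U\big)
=e^{-\cE u_t}\Big(\sum_{j,k}c_{jk}\,\partial^2_{z_j\overline{z_k}}v-\cE v\,\det U\Big)
=\sum_k\partial_{\overline{z_k}}\Big(e^{-\cE u_t}\sum_jc_{jk}\,\partial_{z_j}v\Big),
\]
and the last expression has integral zero.
\end{proof}

Next we lift $V$ to a larger space, on which $U(2)$ acts. Let $\cP$ be the space of maps $p:\C^2\to\C^N$ whose $j$-th coordinate is a homogeneous polynomial of degree $m_j$. Thus
\[
p(\lambda\xi)=\delta_\lambda p(\xi),\qquad \lambda\in\C,\ \xi\in\C^2 .
\]
Let $\cQ$ be defined in the same way with the degrees $m_j-1$. For unit weights, $\cP$ consists of the linear maps and $\cQ=\C^N$. Both spaces carry the Hermitian product of $L^2(\sigma;\C^N)$, where $\sigma$ is the uniform probability on the unit sphere $S^3\subset\C^2$, and the corresponding Lebesgue measure $\ell$. For $V\in\cS$ and $p\in\cP$, define a number $\Phi_V(p)$ and a Hermitian operator $H_V(p)$ on $\cQ$ by
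\begin{align}
\Phi_V(p)&=\int_{S^3}(V+\cE V)(p(\xi))\,d\sigma(\xi),\label{eq:Phi}\\
\langle H_V(p)q,q\rangle&=\int_{S^3}\big\langle \Hess V(p(\xi))\,q(\xi),q(\xi)\big\rangle\,d\sigma(\xi).\label{eq:H}
\end{align}
Both are linear in $V$, and $H_V\ge0$ when $V$ is psh. If $V\in\cS_+$, then $H_V\ge\epsilon I$, and $\Phi_V(p)\ge V(0)+\epsilon\|p\|^2$ by \eqref{eq:coercive}.

\begin{lem}[Dimensional reduction]\label{lem:red}
There is a constant $c>0$, depending only on the weights, such that for all $V\in\cS_+$ and $\xi\in S^3$, the map $p\mapsto p(\xi)$ sends the measure $e^{-\Phi_V}\det H_V\,d\ell$ on $\cP$ to the measure $c\,e^{-V}d\ell$ on $\C^N$.
\end{lem}

\begin{proof}
The group $U(2)$ acts unitarily on $\cP$ and $\cQ$ by composition. This action preserves $\Phi_V$ and conjugates $H_V$, so it preserves the measure on $\cP$. We may therefore take $\xi=(1,0)$. Every $p\in\cP$ can be written uniquely as
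\[
p(a,b)=\delta_az+b\,q(a,b),\qquad z=p(1,0)\in\C^N,\quad q\in\cQ .
\]
This is a linear change of variables. So it suffices to show that, for fixed $z$, the integral of $e^{-\Phi_V(p)}\det H_V(p)$ over $q\in\cQ$ equals $e^{-V(z)}$ times a constant depending only on the weights. We shall apply Fact~\ref{fact:DH} on $\cQ$ to the function
\[
u(q)=\int_{S^3}\frac{V\big(\delta_az+b\,q(a,b)\big)-V(\delta_az)}{|b|^2}\,d\sigma(a,b).
\]
Under $\sigma$ we have $(a,b)=(\sqrt{1-s}\,e^{i\theta},\sqrt s\,e^{i\theta'})$, with $s\in[0,1]$ and the two angles uniform and independent. In particular $1/|b|$ is integrable. The numerator and each of its derivatives in $q$ are bounded by $|b|$ times a polynomial in $\|q\|$. Hence $u$ is smooth, with derivatives of polynomial growth. In the complex Hessian the factors $|b|^2$ cancel, and
\begin{equation}\label{eq:hessu}
\Hess u(q)=H_V(p)\ge\epsilon I .
\end{equation}

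For $\lambda\in\C$ put $q_\lambda(a,b)=\lambda\,q(a,\lambda b)$. The monomials $a^{m_j-k}b^{k-1}e_j$, for $1\le j\le N$ and $1\le k\le m_j$, form an orthogonal basis of $\cQ$, and $q\mapsto q_\lambda$ multiplies such a monomial by $\lambda^k$. This is thus an action with positive weights $k$. Replacing $q$ by $q_\lambda$ replaces $p(a,b)$ by $p(a,\lambda b)$, so $u(q_\lambda)=u(q)$ when $|\lambda|=1$. Thus $u$ belongs to the class $\cS_+$ of $\cQ$. We write $\cE u$ for the operator $\cE$ of this action applied to $u$, and we claim that
\begin{equation}\label{eq:moment}
\Phi_V(p)=V(z)+\cE u(q).
\end{equation}

For $\alpha,\beta\ge0$, let $v(\alpha,\beta)$ be the average of $V\big(p(\sqrt\alpha\,e^{i\theta},\sqrt\beta\,e^{i\theta'})\big)$ over $\theta$ and $\theta'$. The function $v$ is continuous, and smooth for $\alpha,\beta>0$, with $\partial_\alpha v=O(\alpha^{-1/2})$ and $\partial_\beta v=O(\beta^{-1/2})$ on bounded sets. Since $V$ is invariant, $v(1,0)=V(z)$. For $r>0$,
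\[
u(q_r)=\int_0^1\frac{v(1-s,r^2s)-v(1-s,0)}{s}\,ds,
\qquad\text{whence}\qquad
\cE u(q)=\int_0^1\partial_\beta v(1-s,s)\,ds .
\]
On the other hand $\cE V(p(\xi))=\frac12\frac d{dr}\big|_{r=1}V(p(r\xi))$, which gives
\[
\Phi_V(p)=\int_0^1\big(v+(1-s)\,\partial_\alpha v+s\,\partial_\beta v\big)(1-s,s)\,ds .
\]
Subtracting, we get
\[
\Phi_V(p)-\cE u(q)=-\int_0^1\frac d{ds}\big[(1-s)\,v(1-s,s)\big]\,ds=v(1,0),
\]
which is \eqref{eq:moment}. By \eqref{eq:hessu}, \eqref{eq:moment} and Fact~\ref{fact:DH},
\[
\int_\cQ e^{-\Phi_V(p)}\det H_V(p)\,d\ell(q)=e^{-V(z)}\,\frac{\pi^{\dim\cQ}}{m_1!\cdots m_N!}.\qedhere
\]
\end{proof}

For $V\in\cS_+$, let $\mu_V$ and $\nu_V$ be the probability measures on $\C^N$ and on $\cP$ with densities proportional to $e^{-V}$ and to $e^{-\Phi_V}\det H_V$. A matrix $T$ that commutes with $\Lambda$ acts on $\cQ$ by $\widehat Tq=T\circ q$. The map $T\mapsto\widehat T$ respects sums, products and adjoints. Since the homogeneous polynomials of degree $k-1$ on $\C^2$ form a space of dimension $k$, we have
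\begin{equation}\label{eq:trace}
\Tr\widehat T=\Tr(\Lambda T).
\end{equation}

\begin{lem}[Second moments]\label{lem:cov}
Let $V\in\cS_+$, and let $T$ be a Hermitian matrix commuting with $\Lambda$. Then
\[
\int_{\C^N}\langle\Lambda Tz,z\rangle\,d\mu_V(z)=\int_\cP\Tr\big(H_V(p)^{-1}\widehat T\big)\,d\nu_V(p).
\]
\end{lem}

\begin{proof}
The function $W(z)=\langle Tz,z\rangle$ belongs to $\cS$, with $\cE W=\langle\Lambda Tz,z\rangle$ and $H_W=\widehat T$. For small $|t|$ we have $V+tW\in\cS_+$, so Lemma~\ref{lem:red} gives
\[
c\int_{\C^N}e^{-V-tW}\,d\ell=\int_\cP e^{-\Phi_V-t\Phi_W}\det\big(H_V+t\widehat T\big)\,d\ell .
\]
Taking logarithmic derivatives at $t=0$, we find
\[
-\int W\,d\mu_V=-\int\Phi_W\,d\nu_V+\int\Tr\big(H_V^{-1}\widehat T\big)\,d\nu_V .
\]
By Lemma~\ref{lem:red} again, $p(\xi)$ has law $\mu_V$ under $\nu_V$, for every $\xi\in S^3$. So \eqref{eq:Phi} yields $\int\Phi_W\,d\nu_V=\int(W+\cE W)\,d\mu_V$, and the lemma follows.
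\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We first prove the monotonicity for smooth weights.

\begin{lem}[Monotonicity]\label{lem:mono}
Let $\varphi,\psi\in\cS$ be psh functions on $\C^n$. Then $F(\rho)=\E\,e^{-\varphi(X)-\psi(Y_\rho)}$ is nondecreasing on $[0,1]$.
\end{lem}

\begin{proof}
The functions $\varphi,\psi$ are bounded below by their values at $0$. So $F$ is continuous, and we may assume that $0<\rho<1$. We apply Section~\ref{sec:loc} to $\C^N=\C^n\times\C^n$, with the weights $m_1,\dots,m_n$ on each factor. The vector $(X,Y_\rho)$ has density $\pi^{-N}\det G\;e^{-\langle Gz,z\rangle}$, where
\[
G=(I+R)^{-1},\qquad R=\begin{pmatrix}0&\delta_\rho\\ \delta_\rho&0\end{pmatrix},\qquad \|R\|<1 .
\]
Hence $F(\rho)=\pi^{-N}\det G\int e^{-V}d\ell$, where, for $z=(x,y)$,
\[
V(z)=\langle Gz,z\rangle+\varphi(x)+\psi(y).
\]
The matrices $\Lambda,R,G$ commute, and $V\in\cS_+$. Since $\rho\,\partial_\rho R=\Lambda R$, we have $\rho\,\partial_\rho G=-\Lambda GRG$. By Lemma~\ref{lem:cov} and \eqref{eq:trace},
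\begin{align}
\rho\,\frac{F'(\rho)}{F(\rho)}
&=\int\langle\Lambda GRGz,z\rangle\,d\mu_V-\Tr(\Lambda GR)\notag\\
&=\int_\cP\Big[\Tr\big(H_V(p)^{-1}\widehat G\widehat R\widehat G\big)-\Tr\big(\widehat G\widehat R\big)\Big]\,d\nu_V(p).\label{eq:deriv}
\end{align}

We show that the bracket is nonnegative for each $p$. The space $\cQ$ is the orthogonal sum of two subspaces of equal dimension, corresponding to the variables $x$ and $y$, and $\widehat R$ exchanges them. By \eqref{eq:H}, $H_V(p)=\widehat G+K$, where $K$ comes from $\varphi(x)+\psi(y)$. Thus $K$ is \emph{block diagonal}, and $K\ge0$ because $\varphi$ and $\psi$ are psh. Keeping $K$ fixed, consider for $s$ near $1$
\[
d(s)=\det\big(I+(I+s\widehat R)K\big)=\det(I+s\widehat R)\,\det\big((I+s\widehat R)^{-1}+K\big).
\]
The second expression shows that the bracket in \eqref{eq:deriv} equals $-d'(1)/d(1)$. With $J=K^{1/2}(I+K)^{-1/2}$, the first expression gives
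\[
d(s)=\det\big(I+K+sK^{1/2}\widehat RK^{1/2}\big)=\det(I+K)\,\det\big(I+sJ\widehat RJ\big).
\]
The operator $J\widehat RJ$ is Hermitian, has norm less than $1$, and its diagonal blocks vanish. Its eigenvalues therefore come in pairs $\pm\tau_i$ with $0\le\tau_i<1$. Hence
\[
d(s)=\det(I+K)\prod_i(1-s^2\tau_i^2),\qquad -\frac{d'(1)}{d(1)}=\sum_i\frac{2\tau_i^2}{1-\tau_i^2}\ge0 .\qedhere
\]
\end{proof}

We now pass to sets, which we may assume to be nonempty. For $A\in\cB$ consider the gauge
\[
h_A(z)=\inf\{t>0\ ;\ \delta_{1/t}z\in A\}.
\]
It satisfies $h_A(\delta_\lambda z)=|\lambda|\,h_A(z)$ and $A=\{h_A<1\}$. Moreover $h_A(z)\le C(1+|z|)$, since $A$ contains a ball around $0$. The open set
\[
\{(z,\lambda)\in\C^n\times\C\ ;\ \delta_\lambda z\in A\}=\{(z,\lambda)\ ;\ |\lambda|\,h_A(z)<1\}
\]
is pseudoconvex, being the preimage of $A$ under an entire map. By the classical criterion for Hartogs domains, $\log h_A$ is psh (or identically $-\infty$). The set $\{h_A=1\}$ is Lebesgue null, because its images under the maps $\delta_r$, $r>0$, are uncountably many disjoint Borel sets.

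For each integer $k\ge1$, the function $h_A^k$ is nonnegative, invariant, psh and of polynomial growth. Its convolutions with smooth, radial, compactly supported approximations of the identity are nonnegative psh elements of $\cS$, and they converge to $h_A^k$ pointwise. The same holds for $B$. By Lemma~\ref{lem:mono} and bounded convergence, $\E\exp\big(-h_A(X)^k-h_B(Y_\rho)^k\big)$ is nondecreasing in $\rho$. As $k\to\infty$ we have $e^{-h_A^k}\to\one_A$ and $e^{-h_B^k}\to\one_B$ almost everywhere. This proves the monotonicity in Theorem~\ref{thm:main}, and \eqref{eq:gci} is the comparison of $\rho=0$ with $\rho=1$.

\medskip

For the equality cases we examine the first nontrivial terms of a Hermite expansion, as De, Nadimpalli and Servedio \cite{DNS} did in the real setting. These terms involve the Hermitian operator $M_A$ on $\C^n$ defined by
\[
\langle M_Av,v\rangle=\int_A\big(|v|^2-|\langle z,v\rangle|^2\big)\,d\gamma(z).
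\]

\begin{lem}[Rigidity]\label{lem:rigid}
Let $A\in\cB$ be nonempty. Then $M_A$ commutes with every $\delta_\lambda$, $M_A\ge0$, and $A+\ker M_A=A$.
\end{lem}

\begin{proof}
Since $A$ and $\gamma$ are invariant, $M_A$ commutes with $\delta_\lambda$ for $|\lambda|=1$, hence for all $\lambda$.

We use H\"ormander's theorem \cite[Theorem 2.2.1$'$]{Hor65}: on a pseudoconvex open set $A$, every $\overline\partial$-closed form $\sum\alpha_j\,d\overline{z_j}$ with coefficients in $L^2(A,\gamma)$ equals $\overline\partial u$ for some $u$ with $\int_A|u|^2d\gamma\le\int_A\sum|\alpha_j|^2d\gamma$. Let $\Pi$ be the orthogonal projection of $L^2(A,\gamma)$ onto the holomorphic functions. The theorem implies that the Hermitian form
\[
Q(w)=\int_A\sum_j|\partial_{\overline{z_j}}w|^2\,d\gamma-\int_A|w-\Pi w|^2\,d\gamma
\]
is nonnegative on the smooth functions $w$ for which $w$ and $\overline\partial w$ are in $L^2(A,\gamma)$.

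Take $w_0(z)=\overline{\langle z,v\rangle}$. If $h\in L^2(A,\gamma)$ is holomorphic, then the mean of $h\overline{w_0}$ over any orbit $\{\delta_{e^{i\theta}}z\}$ in $A$ equals its value at the origin, because $A$ is balanced. This value is $0$. Hence $\Pi w_0=0$ and $\langle M_Av,v\rangle=Q(w_0)\ge0$.

If $v\in\ker M_A$, then $Q(w_0)=0$, so $w_0$ is $Q$-orthogonal to every $\chi\in C_c^\infty(\C^n)$. This reads
\[
0=\int_A\Big(\sum_j\overline{v_j}\,\partial_{\overline{z_j}}\chi-\langle z,v\rangle\chi\Big)d\gamma
=\pi^{-n}\int_A\sum_j\overline{v_j}\,\partial_{\overline{z_j}}\big(\chi e^{-|z|^2}\big)\,d\ell .
\]
So $\sum_j\overline{v_j}\,\partial_{\overline{z_j}}\one_A=0$ as a distribution on $\C^n$. Since $\one_A$ is real, it follows that $A+v=A$ up to a null set. As $\ker M_A$ is stable under the maps $\delta_r$, the same is true of every set $\delta_rA=\{h_A<r\}$, $r>0$. Thus the psh functions $h_A(\cdot+v)$ and $h_A$ agree almost everywhere, hence everywhere.
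\end{proof}

The condition for equality in Theorem~\ref{thm:main} is sufficient, by independence. Conversely, assume equality in \eqref{eq:gci}. Then $\mathbb P(X\in A,\,Y_\rho\in B)$ does not depend on $\rho$. Let $(\cH_{\alpha\beta})_{\alpha,\beta\in\N^n}$ be the orthonormal basis of $L^2(\gamma)$ formed by the complex Hermite polynomials \cite{Ito}. Each is a product of polynomials in the separate variables $z_j$, and
\[
\cH_{\alpha\beta}\circ\delta_{e^{i\theta}}=e^{i\theta\,m\cdot(\alpha-\beta)}\cH_{\alpha\beta},\qquad
\E\big(\cH_{\alpha\beta}(Y_\rho)\,|\,X\big)=\rho^{m\cdot(\alpha+\beta)}\cH_{\alpha\beta}(X).
\]
In particular $\cH_{e_ie_j}=z_i\overline{z_j}-\one_{i=j}$. Let $a_{\alpha\beta}$ and $b_{\alpha\beta}$ be the coefficients of $\one_A$ and $\one_B$. By invariance they vanish unless $m\cdot\alpha=m\cdot\beta$. The coefficient of $\rho^{2k}$ in $\mathbb P(X\in A,\,Y_\rho\in B)$ must be zero, so
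\begin{equation}\label{eq:coef}
\sum_{m\cdot\alpha=m\cdot\beta=k}a_{\alpha\beta}\,\overline{b_{\alpha\beta}}=0\qquad\text{for all }k\ge1 .
\end{equation}

Let $E_k\subset\C^n$ be the span of the $e_j$ with $m_j=k$. It is stable under $M_A$ and $M_B$. We show by induction on $k$ that there is an orthogonal decomposition $E_k=E_k'\oplus E_k''$ with $E_k'\subset\ker M_B$ and $E_k''\subset\ker M_A$. Suppose that this is known for all $l<k$, and choose the orthonormal coordinates in each such $E_l$ adapted to its decomposition. By Lemma~\ref{lem:rigid}, for each coordinate of weight less than $k$, one of the functions $\one_A$, $\one_B$ does not depend on it. So $a_{\alpha\beta}\overline{b_{\alpha\beta}}=0$ as soon as $\alpha$ or $\beta$ involves such a coordinate. The only remaining terms in \eqref{eq:coef} have $(\alpha,\beta)=(e_i,e_j)$ with $m_i=m_j=k$, and their sum is the trace of $M_AM_B$ on $E_k$. Both operators are nonnegative, so their product vanishes on $E_k$. We can then take $E_k'=M_AE_k$ and $E_k''=E_k\cap\ker M_A$.

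Finally, put $E=\bigoplus_kE_k'$. Lemma~\ref{lem:rigid} gives $A+E^\perp=A$ and $B+E=B$. This completes the proof of Theorem~\ref{thm:main}. \qed

\begin{proof}[Proof of Theorem \ref{thm:fun}]
The function $f$ is invariant, so replacing $g$ by $g^\circ$ changes neither side of \eqref{eq:cor} and preserves the integrability assumptions. If $g$ is psh, then $g^\circ$ is invariant and psh. In both cases we may thus assume that all the sets $A_s=\{f<s\}$ and $B_t=\{g<t\}$ belong to $\cB$. Hoeffding's identity
\[
\int fg\,d\gamma-\int f\,d\gamma\int g\,d\gamma=\iint_{\R^2}\big(\gamma(A_s\cap B_t)-\gamma(A_s)\gamma(B_t)\big)\,ds\,dt
\]
and Theorem~\ref{thm:main} give \eqref{eq:cor}.

In case of equality, the integrand vanishes almost everywhere. It then vanishes everywhere, being continuous along increasing sequences $(s,t)$. For a set $A$, let $N(A)$ be the largest complex subspace with $A+N(A)=A$. Theorem~\ref{thm:main} gives $N(A_s)^\perp\subset N(B_t)$ for all $s,t$; this is trivial if one of the sets is empty. Let $E$ be the span of all the spaces $N(A_s)^\perp$. Then $f$ is invariant under translations by $E^\perp$, and $g$ under translations by $E$. The converse follows from independence.
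\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poly}]
Take unit weights. The first assertion is \eqref{eq:gci}. For the second, we may assume $st\ne0$. The functions $\log u$ and $\log v$ are invariant and psh. So Theorem~\ref{thm:fun} applies to $\mathrm{sign}(s)\min(u^s,L)$ and $\mathrm{sign}(t)\min(v^t,L)$ for every $L>0$. Let $L\to\infty$ and use monotone convergence.
\end{proof}

Let us indicate how the argument relates to Royen's. Take unit weights and $V(z)=\langle Gz,z\rangle+\sum_jv_j(|z_j|^2)$. For $p(a,b)=az+bz'$ and $r_j=|z_j|^2+|z_j'|^2$, formulas \eqref{eq:Phi} and \eqref{eq:H} become
\[
\Phi_V(p)=\langle Gz,z\rangle+\langle Gz',z'\rangle+\sum_jv_j(r_j),\qquad H_V(p)=G+\mathrm{diag}\big(v_j'(r_j)\big).
\]
The additional Gaussian vector $z'$ raises the shape parameter of the underlying multivariate gamma law by one, which is what Royen obtains through Laplace transforms. This step can be read as a dimensional reduction in the sense of Parisi and Sourlas \cite{PS}. That reading, for which we claim no priority, suggested Lemma~\ref{lem:red}. The averages over $S^3$ extend it to weights with no product structure.

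\section{The symmetry assumption}\label{sec:sym}

\begin{proof}[Proof of Theorem \ref{thm:sym}(a)]
If $P$ is a nonconstant $\Gamma$-invariant polynomial, then $\{\Re P<0\}$ and $\{-\Re P<0\}$ are disjoint sets of positive measure, and \eqref{eq:gci} fails.

Assume that there is no such polynomial, and choose orthonormal coordinates in which $\Gamma$ is diagonal. The identity component $\Gamma_0$ is a torus of some dimension $r$, which acts on $z_j$ through a character $\chi_j\in\Z^r$. There is no nonzero $\alpha\in\N^n$ with $\sum\alpha_j\chi_j=0$. Otherwise $z^\alpha$ would be $\Gamma_0$-invariant, and a power of it would be $\Gamma$-invariant. By Gordan's theorem of the alternative, there is $\eta\in\Z^r$ such that $m_j=\eta\cdot\chi_j>0$ for all $j$. For these weights $\Gamma$ contains every $\delta_{e^{i\theta}}$, and Theorem~\ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sym}(b)]
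We first show that centering is not enough for functions on $\C$. Write $z=x+iy$, let $\gamma_1$ be the Gaussian measure on $\C$, and put
\[
f=3|z|^4+4(|z|^2-3)\,\Re(z^2)=7x^4+6x^2y^2-y^4-12x^2+12y^2 .
\]
Then $\Delta f=96x^2\ge0$. Moreover $\int fz^k\,d\gamma_1=0$ for all $k\ge1$: only $k=2$ needs checking, and $\int(|z|^2-3)|z|^4\,d\gamma_1=0$. Averaging $f$ in $x$ gives $-y^4+15y^2-\frac34$. Since $\int y^{2k+2}d\gamma_1=(k+\frac12)\int y^{2k}d\gamma_1$, we get $\int f\,d\gamma_1=6$ and
\[
\Cov_{\gamma_1}(f,y^{2k})=k(13-k)\int y^{2k}\,d\gamma_1 .
\]
So the subharmonic polynomial $g=y^{28}$ satisfies $\Cov_{\gamma_1}(f,g)<0$.

For a real polynomial $u$ and $0<R\le\infty$, let $I_R(u)=\int_{|z|<R}u\,d\gamma_1$, and set
\[
u_R=u-2\,\Re\sum_{k=1}^{\deg u}\frac{I_R(u\,\overline z^k)}{I_R(|z|^{2k})}\,z^k .
\]
Then $\Delta u_R=\Delta u$ and $I_R(u_Rz^k)=0$ for all $k\ge1$. The coefficients of $u_R$ tend to those of $u_\infty$ as $R\to\infty$, and $u_R$ is even if $u$ is. In our case $f_\infty=f$, and $\Cov_{\gamma_1}(f,g_\infty)=\Cov_{\gamma_1}(f,g)<0$. Thus $f,g_\infty$ are subharmonic polynomials, orthogonal to all $z^k$ with $k\ge1$, for which \eqref{eq:cor} fails.

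To pass to sets, take $R$ large and $\epsilon=R^{-29}$, so that $\epsilon|f_R|\le\frac18$ and $\epsilon|g_R|\le\frac18$ on $\{|z|<R\}$. Define
\begin{align*}
A&=\big\{(z,w_1,w_2)\in\C^3\ ;\ |z|<R,\ e^{-|w_1|^2}>\tfrac12+\epsilon f_R(z)\big\},\\
B&=\big\{(z,w_1,w_2)\in\C^3\ ;\ |z|<R,\ e^{-|w_2|^2}>\tfrac12+\epsilon g_R(z)\big\}.
\end{align*}
These are symmetric domains containing the origin. The function $\kappa(s)=-\log(-\log s)$ is convex and increasing on $(1/e,1)\supset[\frac38,\frac58]$. So $A$ is the set where the psh function $\log|w_1|^2+\kappa(\frac12+\epsilon f_R(z))$ on $\{|z|<R\}\times\C^2$ is negative, and $A$ is pseudoconvex. For fixed $z$, the section of $A$ is a centered disc times $\C$, of Gaussian measure $\frac12-\epsilon f_R(z)$. Hence, for every holomorphic polynomial $P$,
\[
\int_AP\,d\gamma=\int_{|z|<R}P(z,0,0)\big(\tfrac12-\epsilon f_R(z)\big)\,d\gamma_1(z)=P(0)\,\gamma(A).
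\]
The same arguments apply to $B$. Finally, $I_R(1)=1-e^{-R^2}$, and so
\begin{align*}
\gamma(A\cap B)-\gamma(A)\gamma(B)
&=I_R\big((\tfrac12-\epsilon f_R)(\tfrac12-\epsilon g_R)\big)-I_R\big(\tfrac12-\epsilon f_R\big)\,I_R\big(\tfrac12-\epsilon g_R\big)\\
&=\epsilon^2\big(\Cov_{\gamma_1}(f,g)+o(1)\big)+O(e^{-R^2}).
\end{align*}
This is negative for large $R$.
\end{proof}

Two questions are left open here. We do not know whether Theorem~\ref{thm:sym}(a) holds for non-abelian groups. Nor do we know whether the refinement $\gamma(A)\gamma(B)\le\gamma(A\cap B)\,\gamma(A+B)$, proved for centered convex sets by Milman, Nakamura and Tsuji \cite{MNT}, extends to balanced pseudoconvex sets.

\end{document}
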